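\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\m}{\mathfrak m}
\newcommand{\B}{\mathfrak B}
\newcommand{\g}{\gamma}
\newcommand{\pr}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\ADM}{\mathrm{ADM}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

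\begin{document}

\title[The Myers--Perry Penrose inequality]{The Myers--Perry Penrose inequality and the Bartnik mass of rotating horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Computing the Bartnik mass of a horizon takes a sharp Penrose inequality together with extensions that almost saturate it. We supply both for rotating horizons. First, we prove the sharp Penrose inequality with two angular momenta in five spacetime dimensions, with rigidity, for maximal bi-axisymmetric data on the exterior of a ball. Second, we show that the axisymmetric Bartnik mass of a strictly stable rotating horizon is the mass of the Kerr--Newman or Myers--Perry black hole with the same area, angular momenta and charges. The main new tool is a growth argument for conformal maps of the orbit space.
\end{abstract}

\maketitle

\section{Introduction and results}

The quasi-local mass of Bartnik~\cite{Ba89} assigns to a surface the infimum of the ADM masses of its admissible asymptotically flat extensions. To compute it, one needs a lower bound valid for all extensions, and extensions that come close to this bound.

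For non-rotating horizons both are available. An outer-minimizing minimal sphere of area $A$ in a $3$-manifold of non-negative scalar curvature forces $m_{\ADM}\geq\sqrt{A/16\pi}$, by Huisken and Ilmanen~\cite{HI} and Bray~\cite{Br}. Mantoulidis and Schoen~\cite{MS} showed that this value is approached for every horizon metric satisfying a strict stability condition. In the presence of an electric field, the lower bound goes back to Jang~\cite{Ja}. Matching extensions were built by Alaee, Cabrera Pacheco and Cederbaum~\cite{ACC}, under a spectral condition along a path of metrics.

Black holes are expected to rotate. In axisymmetry angular momentum is conserved, and Penrose's heuristic argument predicts that the mass is at least that of the stationary black hole with the same area and conserved quantities, see~\cite{DG}. For three-dimensional data with angular momentum $J_1$ and charge $Q$, the model is the Kerr--Newman black hole and the prediction is
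\begin{equation}\label{eq-KN}
m_{\ADM}^2\geq\frac{A}{16\pi}+\frac{|Q|^2}{2}+\frac{\pi(|Q|^4+4J_1^2)}{A}.
\end{equation}
For four-dimensional data with an $\bS^3$ horizon and angular momenta $J_1,J_2$, the model is the Myers--Perry black hole~\cite{MP} and the prediction is
\begin{equation}\label{eq-MP}
m_{\ADM}^3\geq\frac{27}{2048\pi}\,\frac{(A^2+64\pi^2J_1^2)(A^2+64\pi^2J_2^2)}{A^2}.
\end{equation}

A proof of~\eqref{eq-KN} for axisymmetric electrovacuum exteriors was recently announced in~\cite{OA1}. To our knowledge, \eqref{eq-MP} has remained open. The case $J_1=J_2=0$ is due to Bray and Lee~\cite{BL}; see~\cite{KK,OA2} for spacetime versions. Minimizing the right hand side over $A$ gives the mass--angular momentum inequality of Alaee, Khuri and Kunduri~\cite{AKK}, the analogue of Dain's inequality~\cite{Da}. The closest result is the Penrose-type inequality of Alaee and Kunduri~\cite{AK}, which follows~\cite{CN,KSW}. It is saturated by Myers--Perry, but it involves the size of the horizon in Weyl coordinates and is not a bound in terms of the area and angular momenta alone.

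Our first result is the following; see Theorem~\ref{thm-penrose} for the precise statement.

\begin{thmA}
Consider maximal, asymptotically flat, $U(1)^2$-invariant initial data on the exterior of a ball in $\R^4$, with non-negative energy density and no momentum density along the orbits. Suppose that the boundary is minimal and outer-minimizing, of area $A\geq 8\pi\sqrt{|J_1J_2|}$. Then~\eqref{eq-MP} holds.

If $A>8\pi\sqrt{|J_1J_2|}$ and the boundary is strictly outer-minimizing, then equality holds only for the canonical slice of a Myers--Perry black hole.
\end{thmA}

The condition on $A$ is the area--angular momentum inequality of Hollands~\cite{Ho}. Our proof also yields~\eqref{eq-KN} for maximal data with neutral matter. We claim no priority for that inequality, but we need it in this form for our second result, Theorem~\ref{thm-bartnik}.

\begin{thmB}
The axisymmetric Bartnik mass of strictly stable, rotating, minimal Bartnik data on $\bS^2$ (with charge) or on $\bS^3$ is given by equality in~\eqref{eq-KN} or~\eqref{eq-MP}, respectively. It is approached by extensions that are foliated by mean convex spheres and are exactly Kerr--Newman or Myers--Perry outside a compact set.
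\end{thmB}

No smallness of the rotation or the charge is assumed, and stability is imposed only on the given data. Estimates for the Bartnik mass away from time-symmetry were obtained in~\cite{MW}.

The proof of Theorem A takes place on the two-dimensional orbit space. As in~\cite{SZ,KSW,AK}, we compare the data with a stationary black hole by means of the convexity of a harmonic map energy, weighted by a harmonic function $\rho$ that vanishes on the inner boundary. Since the weight vanishes there, the mean curvature of the inner boundary never enters. The comparison can therefore be made outside \emph{any} invariant sphere in the doubled manifold that separates its two ends.

The comparison gives the sharp inequality provided that, along this sphere, $\rho$ has the same flux as in the model and its gradient is at most the surface gravity of the model. We find such a sphere, possibly rough, by growing it outwards. As long as the flux is too small, the lower bound on areas forces the gradient inequality to be strict somewhere, and the sphere can be pushed out there. One-sided boundary conditions of this kind for conformal maps go back to Beurling~\cite{Be}. The extensions in Theorem B follow the collar scheme of~\cite{MS,ACC}, with the path of horizon geometries again supplied by convexity.

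\begin{remark*}
We do not treat non-maximal data. Some restriction on the topology is necessary in Theorem A, since thin black rings have arbitrarily small mass for given angular momentum~\cite{ER}.
\end{remark*}

The plan of the article is as follows. Section~\ref{sec-data} describes the data, the model black holes and the Bartnik mass. Section~\ref{sec-comparison} contains the mass comparison, and Section~\ref{sec-growth} the growth argument. They are combined in Section~\ref{sec-penrose} to prove Theorem A. Collars are constructed in Section~\ref{sec-collars}, and Theorem B is proved in Section~\ref{sec-minimal}.

\section{Rotating initial data sets}\label{sec-data}

Let $n\in\{3,4\}$, and write $\R^3=\C\times\R$ and $\R^4=\C\times\C$. The torus $U(1)^{n-2}$ rotates the complex coordinates $x_ie^{\mathrm i\phi^i}$, with generators $\eta_i=\pr_{\phi^i}$. Let $r$ be the Euclidean radius, $M:=\{r\geq1\}$, and $c_n:=(2\pi)^{n-2}$. The notation $O_l(r^{-\tau})$ includes the corresponding decay of $l$ derivatives.

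\begin{definition}\label{def-data}
A \emph{rotating data set} consists of a metric $\g$, a symmetric $2$-tensor $k$ and vector fields $E,B$ on $M$, all smooth and invariant, with $E=B=0$ if $n=4$, such that
\begin{enumerate}[(i)]
\item $\g-\delta=O_2(r^{-\tau})$ and $k,E,B=O(r^{-1-\tau})$ for some $\tau>\frac{n-2}2$, and the scalar curvature $R(\g)$ is integrable,
\item $\tr_\g k=0$ and $\dv_\g E=\dv_\g B=0$,
\item the matter densities
\[
16\pi\mu:=R(\g)-|k|^2-2|E|^2-2|B|^2,\qquad 8\pi\mathcal J:=\dv_\g k+2E\times B
\]
satisfy $\mu\geq0$ and $\mathcal J(\eta_i)=0$.
\end{enumerate}
\end{definition}

We may and do assume $\tau<n-2$. In both dimensions $m_{\ADM}$ is the usual flux integral divided by $16\pi$. The boundary is \emph{(strictly) outer-minimizing} if every other hypersurface enclosing it, in the sense of sets of finite perimeter, has no smaller (strictly larger) area.

\subsection{Reduction to the orbit space}

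Let $\Pi$ be the plane on which the complex coordinates are real. The orbit space $\mathcal O$ is a half (if $n=3$) or a quarter (if $n=4$) of $\Pi\cap M$. It is bounded by an arc and two half-axes $\Gamma_\pm$. Away from the axes,
\[
\g=\bar\g+G_{ij}(d\phi^i+\mathcal A^i)(d\phi^j+\mathcal A^j),\qquad G_{ij}=\g(\eta_i,\eta_j).
\]
Set
\[
f:=\det G,\qquad q:=f\bar\g.
\]
A curve from $\Gamma_-$ to $\Gamma_+$ is called a \emph{crossing curve}. The area of the hypersurface over it is $c_n$ times its $q$-length.

An invariant vector field $W$ splits into a part $W^v$ tangent to the orbits and a horizontal part $W^h$. The $1$-form $W^\dagger:=\mathrm{vol}_\g(W,\cdot,\eta_1,\dots,\eta_{n-2})$ descends to $\mathcal O$ and has $\bar\g$-norm $\sqrt f\,|W^h|$. It satisfies $dW^\dagger=\sqrt f\,\dv W\,dA_{\bar\g}$. We label the axes so that the outward flux of $W$ is $c_n\int W^\dagger$ along crossing curves.

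Let $P_i$ be the vector field dual to $k(\eta_i,\cdot)$, so that $\dv P_i=(\dv k)(\eta_i)$. By (ii) and (iii) there are potentials on $\mathcal O$ with
\begin{equation}\label{eq-potentials}
d\chi=E^\dagger+\mathrm iB^\dagger,\qquad dY_i=2P_i^\dagger+2\im(\bar\chi\,d\chi),
\end{equation}
where $\chi=0$ if $n=4$. They are constant on each axis, and we normalize them to take opposite values on the two axes. Then
\[
Q:=\chi|_{\Gamma_+},\qquad J_i:=\frac{c_n}{8\pi}\,Y_i|_{\Gamma_+}
\]
are the electric plus $\mathrm i$ times the magnetic charge, and the conserved angular momenta. If $\chi=0$, then $J_i=\frac1{8\pi}\int_{\pr M}k(\eta_i,\nu)$. We refer to $Q$ and the $J_i$ together as the \emph{charges}.

The positive definite Hermitian $3\times3$ matrices, with the metric $\frac18\tr(\Phi^{-1}d\Phi)^2$, form a Hadamard manifold on which the congruences $\Phi\mapsto C^*\Phi C$ act isometrically. Following Mazur~\cite{Maz} and Maison~\cite{Mai}, we encode the data in the map $\Phi:=U^*DU$, where
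\begin{align*}
D&=\diag(f^{-1},1,f),&U&=\begin{pmatrix}1&\sqrt2\chi&|\chi|^2+\mathrm iY_1\\0&1&\sqrt2\bar\chi\\0&0&1\end{pmatrix}&&\text{if }n=3,\\
D&=\diag(f^{-1},G),&U&=\begin{pmatrix}1&Y_1&Y_2\\0&1&0\\0&0&1\end{pmatrix}&&\text{if }n=4.
\end{align*}
Matrices of this form fill out a totally geodesic copy of $\C H^2$ or $SL(3,\R)/SO(3)$, respectively, on which $G$ and the potentials are global coordinates. The values $U_\pm$ of $U$ on $\Gamma_\pm$ depend only on the charges.

\begin{lemma}\label{lem-reduction}
Let $k^\circ$ be $k$ with its mixed horizontal-vertical components removed. The Gaussian curvature of $q$ satisfies
\begin{multline}\label{eq-reduction}
f\big(K(q)-|d\Phi|_q^2\big)=8\pi\mu+\tfrac18G_{ij}(d\mathcal A^i)_{ab}(d\mathcal A^j)^{ab}\\
+\tfrac12|k^\circ|^2+|E^v|^2+|B^v|^2\geq0.
\end{multline}
\end{lemma}

\begin{proof}
With norms taken in $\bar\g$, the Kaluza--Klein formula reads
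\[
\tfrac12R(\g)=K(\bar\g)-\tfrac12\Delta_{\bar\g}\log f-\tfrac18\tr(D^{-1}dD)^2-\tfrac18G_{ij}(d\mathcal A^i)_{ab}(d\mathcal A^j)^{ab}.
\]
The first two terms on the right add up to $fK(q)$. With $\vartheta:=dU\,U^{-1}$ we have
\[
|d\Phi|^2=\tfrac18\tr(D^{-1}dD)^2+\tfrac14\tr(D^{-1}\vartheta^*D\vartheta).
\]
The non-zero entries of $\vartheta$ are $\vartheta_{12}=\bar\vartheta_{23}=\sqrt2\,d\chi$ and $\vartheta_{13}=2\mathrm iP_1^\dagger$ if $n=3$, and $\vartheta_{1,i+1}=2P_i^\dagger$ if $n=4$. So the last term equals $G^{ij}\langle P_i^h,P_j^h\rangle+|E^h|^2+|B^h|^2$. Finally, $|k|^2=|k^\circ|^2+2G^{ij}\langle P_i^h,P_j^h\rangle$.
\end{proof}

Let $Z$ be the complex coordinate on $\Pi$ with $\im Z=x_1$ if $n=3$, and $Z=x_1+\mathrm ix_2$ if $n=4$. We call an isothermal coordinate for $\bar\g$ near infinity \emph{standard} if it is of the form $Z+O_2(r^{1-\tau})$ and commutes with the reflections in the axes. The next lemma is well known for $n=3$, cf.~\cite{Ch}.

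\begin{lemma}\label{lem-mass}
There is a standard coordinate that maps $\Pi\cap M$ diffeomorphically onto the complement of an open disc centered at $0$.

Moreover, let $Z$, $r$ and $x_i$ refer to any standard coordinate, and write $\bar\g=e^{2a}|dZ|^2$ and $s=\sum_i\log(|\eta_i|/x_i)$. Then $a$ and the summands of $s$ are $O_1(r^{-\tau})$, and
\begin{equation}\label{eq-mass}
\frac{8\pi}{c_n}m_{\ADM}=\lim_{r\to\infty}\int_{\mathcal O\cap\{|Z|=r\}}\Big(\frac{(n-2)a-s}{r}-\pr_r(a+s)\Big)\prod_ix_i\;|dZ|.
\end{equation}
\end{lemma}

\begin{proof}
Along $\Pi$, the fields $\eta_i/x_i$ are Cartesian coordinate fields, and $\bar\g$ is the Schur complement of $\g$ with respect to them. Hence $\bar\g=\delta+O_2(r^{-\tau})$ is a smooth, reflection invariant metric on $\Pi\cap M$.

Since $1-\tau$ is not an integer, the weighted theory of the Laplacian gives a harmonic function $\im Z+O_2(r^{1-\tau})$ near infinity. By averaging, it can be given the parities of $\im Z$. It then has no flux, and together with its conjugate it forms a standard coordinate. The normalized Riemann map of $\Pi\cap M$ commutes with the reflections by uniqueness. It therefore differs from that coordinate by a holomorphic function which is $O(1)$ if $n=3$ and $O(r^{-1})$ if $n=4$. So it is standard as well.

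A standard coordinate lifts to an equivariant change of coordinates $\mathrm{id}+O_2(r^{1-\tau})$ on $\R^n$, which does not affect the mass~\cite{Ba86}. For $h=\g-\delta$, the mass integrand on a coordinate sphere $S$ is, up to a tangential divergence,
\[
r^{-1}\big((n-1)h_{rr}-\tr_Sh\big)-\pr_r\tr_Sh.
\]
Here $h_{rr}=2a$ and $\tr_Sh=2a+2s$ up to $O_1(r^{-2\tau})$, which gives~\eqref{eq-mass}.
\end{proof}

Using the global coordinate of Lemma~\ref{lem-mass}, put $z:=Z$ if $n=3$ and $z:=Z^2/2$ if $n=4$. Then $y:=\im z=\prod x_i$, and for some $R_*>0$,
\[
\mathcal O=\{|z|\geq R_*,\ y\geq0\},\qquad q=e^{2\alpha}|dz|^2,\qquad e^\alpha=ye^\beta.
\]
The function $\beta$ is smooth on $\mathcal O$, and $e^\beta$ is comparable to $|z|^{(3-n)/2}$. If $\eta$ is the generator that vanishes on a given axis, then smoothness of $\g$ gives $|d|\eta||_{\bar\g}=1$ there. That is,
\begin{equation}\label{eq-cone}
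e^\alpha=y^{-1}|\eta|\sqrt f\,(1+o(1))\qquad\text{as }y\to0,
\end{equation}
locally uniformly along the axis.

\begin{lemma}\label{lem-frame}
Let $\Lambda$ be the positive diagonal matrix with $\Lambda_{jj}^2=D_{jj}$, and let $\mathsf d$ be the Euclidean distance to $\Gamma_\pm$. In any closed sector of $\mathcal O$ that contains $\Gamma_\pm$ but not $\Gamma_\mp$,
\begin{align*}
\Phi&=(\Lambda U_\pm)^*(I+S)(\Lambda U_\pm),\\
d\Phi&=(\Lambda U_\pm)^*\big(2\,d\log\Lambda+O(r^{-1-\tau})\big)(\Lambda U_\pm),
\end{align*}
where $S=O(\mathsf d\,r^{-1-\tau})$ and the diagonal entries of $S$ are $O(r^{-2\tau})$.
\end{lemma}

\begin{proof}
We have $D=\Lambda(I+S')\Lambda$, where $S'=0$ if $n=3$. If $n=4$, the only non-zero entries of $S'$ equal $G_{12}/|\eta_1||\eta_2|$. This function is $O_1(r^{-\tau})$ and odd under both reflections. So $S'=O(\mathsf d\,r^{-1-\tau})$.

The decay of $k,E,B$ gives $\Lambda\vartheta\Lambda^{-1}=O(r^{-1-\tau})$. Integrate the triangular system $d(UU_\pm^{-1})=\vartheta\,UU_\pm^{-1}$ along an arc of constant $r$ starting on $\Gamma_\pm$. For each non-zero entry $\vartheta_{ij}$, the ratio $\Lambda_{jj}/\Lambda_{ii}$ is comparable to a product of positive powers of the $x_l$. Along the arc it is thus bounded by a constant times its final value. It follows that the unipotent matrix $\widehat U:=\Lambda UU_\pm^{-1}\Lambda^{-1}$ is $I+O(\mathsf d\,r^{-1-\tau})$.

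Now $I+S=\widehat U^*(I+S')\widehat U$, which gives the claims on $S$. The formula for $d\Phi$ follows from $d\Phi=U^*(\vartheta^*D+dD+D\vartheta)U$ and $d\log\Lambda=O(1/\mathsf d)$.
\end{proof}

\subsection{The model black holes}

Fix the charges, and let
\[
A_e:=4\pi\sqrt{|Q|^4+4J_1^2}\quad(n=3),\qquad A_e:=8\pi\sqrt{|J_1J_2|}\quad(n=4).
\]
For positive $A\geq A_e$, define $\m(A)$ by equality in~\eqref{eq-KN} or~\eqref{eq-MP}. For $0<A<A_e$ we set $\m(A):=\m(A_e)$. Stable horizons are known not to fall in the latter range~\cite{GJR,Ho}, but Theorems~\ref{thm-penrose} and~\ref{thm-bartnik} do not depend on this.

For every $A>A_e$ there is a sub-extremal Kerr--Newman or Myers--Perry black hole with these charges, horizon area $A$, mass $\m(A)$ and surface gravity $\kappa=8\pi\m'(A)>0$, see~\cite{DG,MP,ER}. Its Boyer--Lindquist slice $\{t=0\}$, including the bifurcation surface, is a rotating data set with minimal boundary. We call it the \emph{model of area $A$}.

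Let $\rho$ be $\sqrt f$ times the Boyer--Lindquist lapse. We use the following classical facts~\cite{Maz,Mai,HY}.
\begin{enumerate}[(M1)]
\item The right hand side of~\eqref{eq-reduction} vanishes, so $-\Delta\alpha=|\nabla\Phi|^2$ in the flat metric $|dz|^2$.
\item The function $\rho$ is harmonic on $\mathcal O$, and $\Phi$ is a harmonic map with weight $\rho$, that is, $\dv(\rho\,\Phi^{-1}\nabla\Phi)=0$.
\item On the horizon, $|d\rho|_q=\kappa$.
\end{enumerate}
Write $R=R(A)$ for the radius $R_*$ of the model. Since $\rho$ is positive, vanishes on $\pr\mathcal O$ and is asymptotic to $y$, we have $\rho=\im(z+R^2/z)$. Hence (M3) says that
\begin{equation}\label{eq-model}
e^{\alpha(Re^{\mathrm i\theta})}=\frac{2\sin\theta}{\kappa},\qquad\text{and so}\qquad 4c_nR=\kappa A=8\pi A\,\m'(A).
\end{equation}
As $\m^{n-1}$ is a positive combination of powers of $A$, the function $\log\m$ is convex in $\log A$. Therefore $R(A)$ is continuous and strictly increasing for $A>A_e$.

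\subsection{Rotating Bartnik mass}

\begin{definition}
\emph{Rotating minimal Bartnik data} $\B=(g,\varpi,e,b)$ on $\Sigma=\bS^{n-1}$ consist of a metric $g$, a $1$-form $\varpi$ and functions $e,b$, all smooth and invariant. We require that $\varpi$ vanishes on vectors orthogonal to the orbits, and that $e=b=0$ if $n=4$. The data are \emph{strictly stable} if the operator
\[
\cL_\B:=-\Delta_g+\tfrac12R(g)-|\varpi|^2-e^2-b^2
\]
has positive first eigenvalue.
\end{definition}

The condition on $\varpi$ is a choice of gauge. The remaining component of an invariant $1$-form is exact, and can be removed by boosting the normal frame.

An \emph{admissible extension} of $\B$ is a rotating data set with $\mu\geq|\mathcal J|$ whose boundary is minimal, outer-minimizing, and induces $\B$. The last condition means that, up to an equivariant orientation preserving diffeomorphism of $\Sigma$,
\[
\g|_{\Sigma}=g,\quad \tr_\Sigma k=0,\quad k(\nu,\cdot)|_\Sigma=\varpi,\quad\g(E,\nu)=e,\quad\g(B,\nu)=b.
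\]
By~\eqref{eq-potentials}, $\B$ determines the potentials along $\Sigma$, and hence the charges. We define
\[
\m_B(\B):=\inf\{m_{\ADM}\text{ of admissible extensions of }\B\}.
\]
By the second variation of area, an admissible extension can exist only if $\cL_\B\geq0$. Strict stability thus excludes only the borderline case.

\section{Mass comparison outside an arbitrary sphere}\label{sec-comparison}

Consider a rotating data set whose boundary is minimal and outer-minimizing, of area $A$. Extend $q$ and $\Phi$ to the upper half-plane $\HH$ by the reflection $z\mapsto R_*^2/\bar z$. Crossing curves now join the two real half-lines in $\overline\HH\setminus\{0\}$. The extension has the following properties.
\begin{enumerate}[(D1)]
\item The map $\Phi$ is locally Lipschitz in $\HH$. The function $\alpha$ is locally $C^{1,1}$, because the boundary arc is a $q$-geodesic. By Lemma~\ref{lem-reduction}, $\mathcal E:=-\Delta\alpha-|\nabla\Phi|^2\geq0$ almost everywhere.
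\item The function $\beta=\alpha-\log y$ is locally Lipschitz on $\overline\HH\setminus\{0\}$. Since $e^{\beta(z)}=(R_*/|z|)^4e^{\beta(R_*^2/\bar z)}$, we have $|z|e^{\beta(z)}\to\infty$ as $z\to0$.
\item Every crossing curve has $q$-length at least $A/c_n$. Indeed, it can be folded into $\mathcal O$ without changing its length.
\end{enumerate}

\begin{prop}\label{prop-comparison}
Let $\alpha_1,\Phi_1,\rho_1,R_1$ belong to the model of area $A_1>A_e$ with the same charges as the data. Let $h(\zeta)=\zeta+O(1)$ be injective, holomorphic and without zeros on a neighborhood of $\{|\zeta|\geq R_1\}$, with $h(\bar\zeta)=\overline{h(\zeta)}$. On $\mathcal O_1:=\HH\cap\{|\zeta|\geq R_1\}$ define
\[
v:=\alpha\circ h+\log|h'|-\alpha_1,\qquad V:=\exp_{\Phi_1}^{-1}(\Phi\circ h).
\]
Then
\begin{multline}\label{eq-comparison}
\frac{8\pi}{c_n}\big(m_{\ADM}-\m(A_1)\big)\geq2R_1\int_0^\pi v(R_1e^{\mathrm i\theta})\sin\theta\,d\theta\\
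+\int_{\mathcal O_1}\rho_1\Big(\big|\nabla|V|\big|^2+|h'|^2\,\mathcal E\circ h\Big).
\end{multline}
\end{prop}

\begin{proof}
The map $h$ sends $\mathcal O_1$ into $\HH$, and each of the two axes into the real half-line of the same sign. We pull back all quantities of the data by $h$ without changing notation, and write $y=\im\zeta$. The function $v$ is Lipschitz on bounded subsets of $\overline{\mathcal O_1}$.

Let $\Phi^t:=\exp_{\Phi_1}(tV)$. Since the target has non-positive curvature, $\pr_t^2|\nabla\Phi^t|^2\geq2|\nabla|V||^2$ pointwise, cf.~\cite{SZ}. Hence
\[
|\nabla\Phi|^2\geq|\nabla\Phi_1|^2+2\langle\nabla V,\nabla\Phi_1\rangle+\big|\nabla|V|\big|^2.
\]
By (M1), (M2) and (D1), the locally Lipschitz vector field
\[
X:=-\rho_1\nabla v+v\nabla\rho_1-2\rho_1\langle V,\nabla\Phi_1\rangle
\]
therefore satisfies $\dv X\geq\rho_1(|\nabla|V||^2+|h'|^2\mathcal E\circ h)$. We integrate this over the part of a large half-annulus where $y>\veps$. We first let $\veps\to0$ and then let the outer radius tend to infinity.

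To compute the boundary terms we use Lemma~\ref{lem-frame}, in which $U_\pm$ are the same for the data and the model. After a congruence by $(\Lambda_1U_\pm)^{-1}$, the matrices $\Phi_1$ and $\Phi$ become
\[
I+S_1\qquad\text{and}\qquad L(I+S)L,\qquad\text{where }L:=\Lambda\Lambda_1^{-1}.
\]
The diagonal matrix $\log L$ is bounded up to the axes, and hence so is $|V|$.

\emph{The axes.} Let $l$ be the position in $D$ of $|\eta|^2$, where $\eta$ is the generator that vanishes on the axis. As $y\to0$, we have $V-2\log L\to0$. Also, $y\,\pr_y\log\Lambda_1$ tends to the diagonal matrix with entry $-1$ in position $1$, entry $1$ in position $l$, and $0$ in the remaining position. Therefore, by~\eqref{eq-cone},
\begin{equation}\label{eq-axis}
2y\langle V,\pr_y\Phi_1\rangle=\log L_{ll}-\log L_{11}+o(1)=v+o(1),
\end{equation}
uniformly on bounded sets. Since $\rho_1/y-\pr_y\rho_1\to0$ and $\rho_1\nabla v\to0$, the flux of $X$ through $\{y=\veps\}$ tends to zero.

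\emph{The inner arc.} Here $\rho_1=0$ and $|\nabla\rho_1|=2\sin\theta$. So the flux of $X$ out of $\mathcal O_1$ is $-2R_1\int_0^\pi v\sin\theta\,d\theta$.

\emph{Infinity.} Let $Z=\zeta$ if $n=3$ and $Z=\sqrt{2\zeta}$ if $n=4$. This is a standard coordinate for both the data and the model, and by conformal invariance we may use it to compute the flux. Put $\dot a:=a-a_1$ and $\dot s:=s-s_1$, in the notation of Lemma~\ref{lem-mass}. Then $v=\dot a+\dot s+O_1(r^{-2\tau})$. Moreover $V=O(r^{-\tau})$, and its diagonal part is $2\log L+O(r^{-2\tau})$. Thus
\[
2\langle V,\pr_r\Phi_1\rangle=\tr(\log L\;\pr_r\log\Lambda_1)+O(r^{-1-2\tau})=\frac{(n-1)\dot s}{r}+O(r^{-1-2\tau}).
\]
Since $\rho_1=y(1-R_1^2/|\zeta|^2)$ and $\pr_ry=(n-2)y/r$, the radial component of $X$ is
\[
y\Big(\frac{(n-2)\dot a-\dot s}{r}-\pr_r(\dot a+\dot s)+O(r^{-1-2\tau})\Big).
\]
By~\eqref{eq-mass} and $2\tau>n-2$, the flux through large arcs tends to the left hand side of~\eqref{eq-comparison}.
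\end{proof}

\section{Conformal maps with a one-sided boundary condition}\label{sec-growth}

We now construct a conformal map for which the boundary integral in~\eqref{eq-comparison} has a sign. No curvature condition is used in this section. We refer to~\cite{Po,Ga} for the standard facts on univalent and bounded holomorphic functions.

Let $\Omega=ye^\beta$, where $\beta$ is any locally Lipschitz function on $\overline\HH\setminus\{0\}$ with $|z|e^{\beta(z)}\to\infty$ as $z\to0$. Let $R>0$, and assume that
\begin{equation}\label{eq-length}
\int_c\Omega\,|dz|\geq4R\qquad\text{for every crossing curve }c.
\end{equation}
Fix $r_0\in(0,R)$ such that $r_0e^\beta\geq2$ on $\{|z|=r_0\}$.

\begin{definition}
For $r_0\leq t\leq R$, let $I_t:=[-2t,2t]$. Let $\cC_t$ be the set of injective holomorphic functions $F$ on $\C\setminus I_t$ such that
\begin{enumerate}[(a)]
\item $F(\bar w)=\overline{F(w)}$, $F(w)=w+O(1)$ at infinity, and $|F|>r_0$,
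\item $1/F'$ is bounded,
\item $|1/F'|\leq\Omega(F)$ almost everywhere on $I_t$, in the sense of non-tangential limits from $\HH$.
\end{enumerate}
For $F\in\cC_t$ we put $\Theta:=\log\big(\Omega(F)|F'|\big)$ on $\HH$.
\end{definition}

\begin{prop}\label{prop-growth}
The set $\cC_R$ is not empty.
\end{prop}

We first record some consequences of (a). The function $F$ maps $\HH$ into $\HH$. The set it omits lies in a disc of radius $2t$ and contains $0$, so $|F|\leq4t$ on $I_t$. The Poisson formula gives, with a real constant $c$,
\[
F(w)=w+c+\frac1\pi\int_{I_t}\frac{\im F(x)}{x-w}\,dx.
\]
Consequently,
\begin{equation}\label{eq-pick}
\im F(w)\geq\im w\ \text{ on }\HH,\qquad F'\geq1\ \text{ on }\R\setminus I_t.
\end{equation}
Finally, $F(w)-w$ has finite Dirichlet integral on $\HH$, because $F$ is injective and bounded on bounded sets.

\begin{lemma}\label{lem-closed}
The set of $t\in[r_0,R]$ with $\cC_t\neq\emptyset$ is closed and contains $r_0$.
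\end{lemma}

\begin{proof}
The inverse $F$ of $z\mapsto z+r_0^2/z$, $|z|>r_0$, satisfies $1/F'=1-r_0^2/z^2$. On the slit this has modulus $2y/r_0\leq\Omega(z)$. So $F\in\cC_{r_0}$.

Let $F_j\in\cC_{t_j}$ with $t_j\to t$, and write $F_j(t_j(\zeta+1/\zeta))=t_j\zeta+\sum_{l\geq0}c_{j,l}\zeta^{-l}$ for $|\zeta|>1$. Then $|c_{j,0}|\leq2t_j$, and $\sum l|c_{j,l}|^2\leq t_j^2$ by the area theorem. Hence a subsequence converges locally uniformly, and also in $L^2$ and almost everywhere on the unit circle. The limit defines an injective $F$ satisfying (a).

By (b), (c) and~\eqref{eq-pick}, the functions $1/F_j'$ are bounded independently of $j$. So $F$ satisfies (b), and in the variable $\zeta$ the boundary values of $1/F_j'$ converge weak-$*$ to those of $1/F'$. As $\Omega(F_j)\to\Omega(F)$ boundedly almost everywhere, (c) passes to the limit.
\end{proof}

The next lemma carries condition (c) into the interior.

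\begin{lemma}\label{lem-interior}
Let $F\in\cC_t$. Let $\omega_w$ be the harmonic measure of $\HH$ at $w$, and put $\epsilon(w):=\omega_w(\R\setminus I_t)$. Then
\[
\Theta(w)\geq-C\,\epsilon(w)\big(1+|\log\im w|\big)-o(1),
\]
uniformly as the distance from $w\in\HH$ to $I_t$ tends to zero. In particular, $\Theta\geq-o(1)$ as $w$ approaches a compact subset of $(-2t,2t)$.
\end{lemma}

\begin{proof}
By (b), (c) and~\eqref{eq-pick},
\[
-\log|F'(w)|\leq\int_{I_t}\big(\log\im F+\beta(F)\big)\,d\omega_w.
\]
Write $\epsilon=\epsilon(w)$. Jensen's inequality and~\eqref{eq-pick} give
\[
\int_{I_t}\log\im F\,d\omega_w\leq(1-\epsilon)\log\frac{\im F(w)}{1-\epsilon}\leq\log\im F(w)+\epsilon\big(1+|\log\im w|\big).
\]
Since $\beta$ is Lipschitz on compact half-annuli,
\[
\int_{I_t}\beta(F)\,d\omega_w\leq\beta(F(w))+C\epsilon+C\int_{I_t}|F-F(w)|\,d\omega_w.
\]
The last integral tends to zero uniformly, because a holomorphic function with finite Dirichlet integral has vanishing mean oscillation. To see this, pass to the disc. The oscillation at any point is bounded by the Dirichlet seminorm, by conformal invariance, and polynomials are dense in this seminorm.
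\end{proof}

\begin{lemma}\label{lem-push}
If $t<R$ and $\cC_t\neq\emptyset$, then $\cC_{t'}\neq\emptyset$ for some $t'\in(t,R]$.
\end{lemma}

\begin{proof}
Let $F\in\cC_t$.

\emph{Step 1: the inequality is strict somewhere.} We claim that there are a compact interval $I'\subset(-2t,2t)$ and $y_0>0$ such that
\begin{equation}\label{eq-strict}
\limsup\Theta(w)>0\quad\text{as }\im w\to0\text{ with }\re w\in I',\ \im F(w)\geq y_0.
\end{equation}
Suppose not, and let $\veps>0$ and $0<y_0<r_0/2$. By the length--area principle, there are small semicircles about $-2t$ and $2t$ whose images have $\Omega$-length less than $\veps$. Form a path from $(-\infty,-2t)$ to $(2t,\infty)$ by following the first semicircle, then a horizontal segment at a small height $\lambda$ above the slit, and then the second semicircle.

The image of this path is a crossing curve in a fixed half-annulus $r_0\leq|z|\leq C$. It has a subarc in $\{y\geq y_0\}$ that joins the two components of $\{y\leq y_0,\ |z|\geq r_0\}$. Adding two vertical segments makes this subarc a crossing curve. Letting $\lambda\to0$, we obtain from~\eqref{eq-length} that $4R\leq4t+2\veps+Cy_0^2$. For small $\veps$ and $y_0$ this contradicts $t<R$.

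\emph{Step 2: it is strict on a whole rescaled half-plane.} Let
\[
\psi(w):=\psi_0(\re w)\max\{\im F(w)-y_0/2,\,0\},
\]
where $\psi_0\geq0$ is continuous, compactly supported in $(-2t,2t)$, and equal to $1$ on $I'$. By~\eqref{eq-strict}, $\ell:=\limsup_{\im w\to0}\psi\Theta$ lies in $(0,\infty]$. Choose points $w_j=x_j+\mathrm i\lambda_j$ realizing this limit, and set $\Theta_j(w):=\Theta(x_j+\lambda_jw)$. By Lemma~\ref{lem-interior},
\begin{equation}\label{eq-weak}
\Theta_j\geq-o(1)\qquad\text{uniformly on bounded subsets of }\HH.
\end{equation}

Finiteness of the Dirichlet integral gives $\im w\,|F'(w)|\to0$ uniformly as $\im w\to0$. Hence $F(x_j+\lambda_jw)-F(w_j)\to0$ locally uniformly in $\HH$. As $\im F(w_j)\geq y_0/2$, the function $\Theta_j$ differs from a harmonic function by $o(1)$, locally uniformly. After passing to a subsequence, $\psi(x_j+\lambda_jw)$ tends to a constant $\psi_\infty$.

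By Harnack's inequality we may also assume that $\Theta_j$ converges locally uniformly, either to $+\infty$ or to a harmonic function $\Theta_\infty$. In the second case $\psi_\infty\Theta_\infty\leq\ell$, with equality at $w=\mathrm i$, so $\Theta_\infty$ is a positive constant. In both cases there is $p\in(0,1)$ such that
\begin{equation}\label{eq-strong}
\Theta_j\geq-2\log p\qquad\text{on any compact subset of $\HH$, for large }j.
\end{equation}

\emph{Step 3: removing a lens.} Define $\cK$ on $\C\setminus[-1,1]$ by
\[
\frac{\cK(w)-p}{\cK(w)+p}=\Big(\frac{w-1}{w+1}\Big)^p.
\]
This is a conformal map onto the exterior of a circular lens with vertices $\pm p$. It is odd, commutes with conjugation, and satisfies $\cK(w)=w+O(1/w)$. The function $1/\cK'$ is bounded. The Poisson formula shows, as above, that $\cK'(x)\geq1$ and $|\cK(x)|<|x|$ for real $x$ with $|x|>1$.

With $\sigma=\frac{w-1}{w+1}$ one finds $\cK'=p^2\sigma^{p-1}(1-\sigma)^2(1-\sigma^p)^{-2}$. On the upper side of $(-1,1)$ we have $\sigma=e^{2\xi+\mathrm i\pi}$ with $\xi\in\R$, and therefore
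\[
|\cK'|\geq p^2\,\frac{\cosh^2\xi}{\cosh^2(p\xi)}.
\]
So $|\cK'|\geq p^2$ on $(-1,1)$, and $|\cK'|\geq2$ outside a compact subinterval. The image of that subinterval is a compact subset of $\HH$. Using~\eqref{eq-strong} on the subinterval and~\eqref{eq-weak} outside it, we obtain for large $j$
\begin{equation}\label{eq-lens}
\Theta_j\circ\cK+\log|\cK'|\geq0\qquad\text{on }(-1,1).
\end{equation}

Put $\cK_j(w):=x_j+\lambda_j\cK((w-x_j)/\lambda_j)$. The function $F\circ\cK_j$ is injective and holomorphic outside the interval $[\cK_j^{-1}(-2t),\cK_j^{-1}(2t)]$. The length of this interval exceeds $4t$ and tends to $4t$ as $j\to\infty$. Conditions (a) and (b) clearly hold. Condition (c) holds on $(x_j-\lambda_j,x_j+\lambda_j)$ by~\eqref{eq-lens}. On the rest of the interval it holds because $\cK_j$ is real there, with $\cK_j'\geq1$. For large $j$, a real translation of $w$ now gives an element of $\cC_{t'}$ with $t<t'\leq R$.
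\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-growth}]
By Lemma~\ref{lem-closed} there is a largest $t\in[r_0,R]$ with $\cC_t\neq\emptyset$. By Lemma~\ref{lem-push} it equals $R$.
\end{proof}

\section{The Penrose inequality}\label{sec-penrose}

\begin{thm}\label{thm-penrose}
Let $n\in\{3,4\}$. A rotating data set whose boundary is minimal and outer-minimizing, of area $A$, satisfies
\[
m_{\ADM}\geq\m(A).
\]
If $A>A_e$ and the boundary is strictly outer-minimizing, then equality holds if and only if the data set is isometric to the model of area $A$.
\end{thm}

\begin{proof}
Fix $A_0>A_e$. We mark the quantities of the models of areas $A_0$ and $A_1$ by the subscripts $0$ and $1$. By (D2), (D3) and~\eqref{eq-model}, the weight
\[
\Omega:=\frac{\kappa_0A_0}{A}\,e^\alpha
\]
satisfies the assumptions of Section~\ref{sec-growth} with $R=R_0$. Choose $F\in\cC_{R_0}$, and let $h(\zeta):=F(w)$, where $w=\zeta+R_0^2/\zeta$ and $|\zeta|>R_0$.

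For $A_1>A_0$ we have $R_1>R_0$, so Proposition~\ref{prop-comparison} applies to $h$. At $\zeta=R_1e^{\mathrm i\theta}$, equation~\eqref{eq-model} gives
\[
v=\Theta(w)+\log\frac A{A_0}+\log\frac{\kappa_1}{\kappa_0}+\log\frac{|1-R_0^2/\zeta^2|}{2\sin\theta}.
\]
Let $A_1\downarrow A_0$, and put $\veps:=R_1-R_0$. The third term tends to zero. The fourth is at least $\log\frac12(1+R_0^2/R_1^2)$, which also tends to zero. For the first term, note that $\im w$ is comparable to $\veps\sin\theta$ and that
\[
\epsilon(w)=\frac2\pi\arctan\frac{R_1^2-R_0^2}{2R_0R_1\sin\theta}\leq\frac{C\veps}{\sin\theta}.
\]
So Lemma~\ref{lem-interior} yields
\begin{equation}\label{eq-negative}
\int_0^\pi\min\Big\{v(R_1e^{\mathrm i\theta})-\log\frac A{A_0},\,0\Big\}\sin\theta\,d\theta\longrightarrow0.
\end{equation}
From~\eqref{eq-comparison} and~\eqref{eq-model} we conclude that
\[
m_{\ADM}\geq\m(A_0)+A_0\,\m'(A_0)\log\frac A{A_0}.
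\]
If $A>A_e$, take $A_0=A$. Otherwise let $A_0\downarrow A_e$ and use $\m'(A_e)=0$. This proves the inequality.

The model attains equality. Conversely, suppose that $m_{\ADM}=\m(A)$, and take $A_0=A>A_e$. By~\eqref{eq-comparison} and~\eqref{eq-negative}, as $A_1\downarrow A$ both $\int_0^\pi|v|\sin\theta\,d\theta$ and the integral over $\mathcal O_1$ tend to zero. The models depend continuously on their area. Hence $\mathcal E\circ h=0$, and the distance between $\Phi\circ h$ and $\Phi_0$ is constant. This distance tends to zero at infinity, so $\Phi\circ h=\Phi_0$.

It follows that $v_0:=\alpha\circ h+\log|h'|-\alpha_0$ is harmonic. It vanishes at infinity, and on the axes by~\eqref{eq-axis}. So $v_0=\sum_{l\geq1}b_l|\zeta|^{-l}\sin l\theta$. On $\{|\zeta|=R_1\}$ we have $v_0-v\to0$ uniformly, and therefore $\int_0^\pi|v_0|\sin\theta\,d\theta\to0$. Since $|\sin l\theta|\leq l\sin\theta$, all $b_l$ vanish.

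Thus $h^*q=q_0$ and $h^*\bar\g=\bar\g_0$. In particular $h$ is Lipschitz up to $\{|\zeta|=R_0\}$. It maps the boundary arc to a crossing curve of length at most $A/c_n$, which meets the axes only at its ends because $f\circ h=f_0$. Fold this curve into $\mathcal O$. As $\pr M$ is strictly outer-minimizing, the result is the boundary arc of $\mathcal O$. So $h$ maps the orbit space of the model onto $\mathcal O$.

Finally, $\mathcal E=0$ means that every term on the right of~\eqref{eq-reduction} vanishes. The connections $\mathcal A^i$ are then flat, so $h$ lifts to an isometry away from the axes. It extends to the metric completions. The fields $k,E,B$ are determined by the potentials, and hence agree with those of the model.
\end{proof}

\section{Collar extensions with angular momentum}\label{sec-collars}

We say that Bartnik data are \emph{polar} if the meridians $\{\phi^i=\mathrm{const}\}$ are orthogonal to the orbits. They are \emph{normalized} if, in addition, the area form is a constant multiple of the standard one. Any Bartnik data can be normalized by an equivariant diffeomorphism: take as meridians the geodesics orthogonal to the orbits, and parametrize them by area.

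Let $\xi\in[0,1]$ be the standard area fraction on $\Sigma$, measured from $\Gamma_-$. For normalized data of area $A=c_nL$ we have
\[
g=f^{-1}L^2d\xi^2+G_{ij}\,d\phi^id\phi^j,\qquad d\chi=L(e+\mathrm ib)\,d\xi,\qquad P_i^\dagger=L\,\varpi(\eta_i)\,d\xi.
\]
So the data are determined by the number $L$ and the curve $\Phi(\xi)$.

Near a pole, let $t=\sqrt\xi$ or $t=\sqrt{1-\xi}$. Let $\eta$ be the generator that vanishes there, and let $l$ be the position of $|\eta|^2$ in $D$. Then $\varpi,e,b$ are smooth at the pole if and only if the potentials are smooth functions of $t^2$ with
\begin{equation}\label{eq-pole}
UU_\pm^{-1}=I+O(t^2),\qquad(UU_\pm^{-1})_{1l}=O(t^4).
\end{equation}
For fixed charges these are affine conditions on the potentials. For $n=3$ this is because $(UU_\pm^{-1})_{13}=|\chi-\chi_\pm|^2+\mathrm i\big(Y_1-Y_{1,\pm}-2\im(\bar\chi_\pm\chi)\big)$.

\begin{lemma}\label{lem-collar}
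Let $\{\B_\sigma\}_{\sigma\in I}$ be a smooth path of polar Bartnik data with fixed charges. Let $u>0$ be a smooth invariant function on $I\times\Sigma$, and let $p>0$ be smooth on $I$. For the metric
\[
\g=\frac{u^2}{p(\sigma)}\,d\sigma^2+g_\sigma,
\]
the potentials determine smooth fields $k,E,B$ that induce $\B_\sigma$ on each leaf and satisfy $\tr k=0$, $\dv E=\dv B=0$ and $\mathcal J=0$. Moreover,
\begin{equation}\label{eq-collar}
8\pi\mu=\frac{\cL_{\B_\sigma}u}{u}-p\,\mathcal R-p'\,\mathcal H,\qquad\mathcal H:=\frac{\tr_{g_\sigma}\pr_\sigma g_\sigma}{4u^2},
\end{equation}
where $\mathcal R$ is a smooth function that does not depend on $p$. The leaves have mean curvature $H=2u\sqrt p\,\mathcal H$.
\end{lemma}

\begin{proof}
Define horizontal fields $E,B,P_i$ by~\eqref{eq-potentials}, and put
\[
k:=\sum_i\big(P_i^\flat\otimes d\phi^i+d\phi^i\otimes P_i^\flat\big).
\]
Near a pole, \eqref{eq-pole} shows that $E^\flat,B^\flat,P_i^\flat$ are combinations of $d\sigma$ and $t\,dt$ with coefficients smooth in $(\sigma,t^2)$. The form $P_i^\flat$ with $\eta_i=\eta$ has an additional factor $t^2$, and $t^2d\phi^i$ is smooth. So all fields are smooth.

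Clearly $k$ is trace-free on the collar and on each leaf. By~\eqref{eq-potentials}, $\dv E=\dv B=0$ and $\mathcal J(\eta_i)=0$. The isometry $\phi\mapsto-\phi$ reverses the sign of $k$, so $\dv k$ has no horizontal part. Neither has $E\times B$. Hence $\mathcal J=0$.

With lapse $N=u/\sqrt p$ and second fundamental form $\mathrm{II}=\pr_\sigma g_\sigma/2N$, we have
\[
\tfrac12R(\g)=\tfrac12R(g_\sigma)-N^{-1}\Delta_{g_\sigma}N-N^{-1}\pr_\sigma H-\tfrac12\big(H^2+|\mathrm{II}|^2\big).
\]
The normal components of $P_i,E,B$ contribute $|\varpi|^2+e^2+b^2$ to $\frac12|k|^2+|E|^2+|B|^2$. The contribution of their tangential components is proportional to $p$. This gives~\eqref{eq-collar}.
\end{proof}

In~\cite{MS,ACC}, the path of metrics comes from the uniformization theorem. Here we use geodesics in the target of $\Phi$.

\begin{lemma}\label{lem-path}
Let $\B_0,\B_1$ be normalized Bartnik data with the same charges and with areas $A_0,A_1$. Let $u_0,u_1>0$ be smooth invariant functions with $\cL_{\B_0}u_0>0$ and $\cL_{\B_1}u_1>0$. Then these are joined by a smooth path $(\B_s,u_s)$, $0\leq s\leq1$, such that each $\B_s$ is normalized, has the same charges and has area $A_0^{1-s}A_1^s$, and such that $u_s>0$ and $\cL_{\B_s}u_s>0$.
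\end{lemma}

\begin{proof}
For $0<\xi<1$, let $s\mapsto\Phi_s(\xi)$ be the geodesic from $\Phi_0(\xi)$ to $\Phi_1(\xi)$, and let $L_s:=L_0^{1-s}L_1^s$. This defines $\B_s$ away from the poles.

To check smoothness at a pole, let $T(t)$ be the diagonal matrix with entry $t^{-1}$ in position $1$, entry $t$ in position $l$, and $1$ in the remaining position. Write
\[
\Phi=(TU_\pm)^*\,\Psi\,(TU_\pm).
\]
The block Cholesky factors of $\Psi$ are $TUU_\pm^{-1}T^{-1}$ and $T^{-1}DT^{-1}$. Comparing their entries with~\eqref{eq-pole} and with the expression for $g$, one sees that normalized data are smooth at the pole, with the given value $U_\pm$, if and only if
\begin{enumerate}[(i)]
\item $\Psi$ extends to a smooth positive definite function near $t=0$ with $\Psi(-t)=T(-1)\Psi(t)T(-1)$,
\item $\Psi(0)$ is diagonal, and $\Psi_{ll}(0)=4L^2\,\Psi_{11}(0)$.
\end{enumerate}
The last equation says that $g$ has no conical singularity.

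Geodesic interpolation is smooth, commutes with congruences, and takes weighted geometric means of diagonal matrices. It therefore preserves (i) and (ii), with $L=L_s$. So $\B_s$ is a smooth path of Bartnik data.

Next, apply~\eqref{eq-reduction} and~\eqref{eq-collar} to a constant path with $p=1$. Then $q=e^{2\varphi}d\sigma^2+L^2d\xi^2$, where $\varphi:=\log(u\sqrt f)$. Denoting $\xi$-derivatives by primes, we obtain
\[
\frac{\cL_\B u}{u}=\frac f{L^2}\big(-\varphi''-(\varphi')^2-|\Phi'|^2\big).
\]
Define $u_s$ by $\varphi_s:=(1-s)\varphi_0+s\varphi_1$. It is smooth and positive on $\Sigma$, since $f_s/(\xi(1-\xi))$ is. By non-positive curvature, $|\Phi_s'|^2$ is convex in $s$, so the bracket is concave in $s$. For some $c>0$ it is at least $c/(\xi(1-\xi))$ at $s=0$ and $s=1$, and hence for all $s$. Thus $\cL_{\B_s}u_s>0$, also at the poles.
\end{proof}

\section{Extensions with minimal boundary}\label{sec-minimal}

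The models are themselves collars as in Lemma~\ref{lem-collar}. Let $\sigma\geq r_+$ be the Boyer--Lindquist radius, let $m$ be the mass, and let $a_i$ be the rotation parameters. If $n=3$, then
\[
u^2=\sigma^2+a_1^2\cos^2\theta,\qquad p=p_0:=\sigma^2-2m\sigma+a_1^2+|Q|^2,
\]
and the square of the area density of the leaves is
\[
\big((\sigma^2+a_1^2)^2-p_0a_1^2\sin^2\theta\big)\sin^2\theta.
\]
If $n=4$, put $\varsigma_i:=\sigma^2+a_i^2$. Then
\[
u^2=\varsigma_1\cos^2\theta+\varsigma_2\sin^2\theta,\qquad p=p_0:=\frac{\varsigma_1\varsigma_2}{\sigma^2}-\frac{8m}{3\pi},
\]
and the square of the area density is
\[
\Big(u^2\varsigma_1\varsigma_2+\frac{8m}{3\pi}\big(a_1^2\varsigma_2\sin^2\theta+a_2^2\varsigma_1\cos^2\theta\big)\Big)\sin^2\theta\cos^2\theta.
\]

In both cases $p_0(r_+)=0$, while $p_0'>0$ and $\mathcal H>0$ for $\sigma\geq r_+$. The leaf $\sigma=r_+$ is normalized. The potentials are analytic functions on the spacetime across its horizon, so the path $(\B_\sigma,u)$ continues smoothly to $\sigma$ slightly below $r_+$. Since $\mu=0$, equation~\eqref{eq-collar} gives
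\begin{equation}\label{eq-model-stable}
\cL_{\B_{r_+}}u=u\,p_0'(r_+)\,\mathcal H>0.
\end{equation}

\begin{thm}\label{thm-bartnik}
Let $\B$ be strictly stable rotating minimal Bartnik data of area $A$ on $\bS^2$ or $\bS^3$. For every $m>\m(A)$ there is an admissible extension of $\B$ such that
\begin{enumerate}[(i)]
\item outside a compact set, it coincides with the model of mass $m$ that has the charges of $\B$,
\item its interior is foliated by spheres of positive mean curvature.
\end{enumerate}
Consequently, $\m_B(\B)=\m(A)$.
\end{thm}

\begin{proof}
Write $m=\m(A_1)$ with $A_1>\max\{A,A_e\}$, and consider the model of area $A_1$. Normalize $\B$, and let $u_0>0$ be a first eigenfunction of $\cL_\B$. It is invariant because the first eigenvalue is simple.

By Lemma~\ref{lem-path} and~\eqref{eq-model-stable}, there is a path $(\B_\sigma,u)$ from $(\B,u_0)$ to the horizon of the model along which $\cL_{\B_\sigma}u>0$. We parametrize it by $\sigma\in[\sigma_0,r_+]$, where $\sigma_0:=r_+-1$. Since $A_1>A$, it has $\mathcal H>0$. We continue it by the leaves of the model for $\sigma\geq r_+$.

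The resulting path has a corner at $r_+$, which we smooth as follows. For small $\lambda>0$, choose a cut-off function $0\leq\psi\leq1$ with $\psi=1$ for $\sigma\leq r_+-\lambda$, with $\psi=0$ near $r_+$, and with $|(\sigma-r_+)\psi'|\leq\lambda$. On $[r_+-\lambda,r_+]$, replace the metrics, the potentials and $u$ by $\psi$ times their values on our path plus $1-\psi$ times their values on the continued model path. As~\eqref{eq-pole} is affine, this gives polar Bartnik data with the same charges.

On this interval the new path is within $O(\lambda)$ of its value at $r_+$. Its velocity is within $O(\lambda)$ of the segment joining the two one-sided velocities at $r_+$. Since $\mathcal H$ is linear in the velocity, the inequalities $\cL_{\B_\sigma}u>0$ and $\mathcal H>0$ persist on $[\sigma_0,r_+]$ for small $\lambda$.

It remains to choose $p$. Fix a smooth function $p_1$ on $[\sigma_0,r_+]$ that equals $\sigma-\sigma_0$ near $\sigma_0$, equals $1$ near $r_+$, and is positive in between. Fix a smooth convex function $\Xi$ with $\Xi(x)=1$ for $x\leq0$ and $\Xi(x)=x$ for $x\geq2$. For $\veps>0$, set
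\[
p:=\veps p_1\ \text{ on }[\sigma_0,r_+],\qquad p:=\veps\,\Xi(p_0/\veps)\ \text{ on }[r_+,\infty).
\]
This function is smooth. By~\eqref{eq-collar}, $\mu>0$ on $[\sigma_0,r_+]$ when $\veps$ is small. Where $p_0\geq2\veps$, the data are those of the model.

In the remaining region, $x:=p_0/\veps$ lies in $[0,2]$, where convexity gives $0\leq\Xi(x)-x\leq2(1-\Xi'(x))$. Subtracting~\eqref{eq-collar} for the model, we find
\[
8\pi\mu=-(p-p_0)\mathcal R-(p-p_0)'\mathcal H\geq\big(1-\Xi'(x)\big)\big(p_0'\mathcal H-2\veps|\mathcal R|\big).
\]
This is non-negative for small $\veps$. Since $\mathcal J=0$, the dominant energy condition holds everywhere.

In the coordinate $\sqrt{\sigma-\sigma_0}$, the data are smooth up to the boundary, which is totally geodesic and induces $\B$. All other leaves have positive mean curvature. The divergence theorem, applied to their unit normal, shows that the boundary is strictly outer-minimizing. This gives the desired extension, and hence $\m_B(\B)\leq\m(A)$. The opposite inequality is Theorem~\ref{thm-penrose}.
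\end{proof}

By (ii) and the maximum principle, these extensions contain no closed minimal hypersurface other than the boundary. So the value of $\m_B(\B)$ is the same if admissible extensions are also required to have this property.

\begin{thebibliography}{99}

\bibitem{ACC} A.~Alaee, A.~J. Cabrera Pacheco, and C.~Cederbaum, \emph{Asymptotically flat extensions with charge}, Adv. Theor. Math. Phys. \textbf{23} (2019).

\bibitem{AKK} A.~Alaee, M.~Khuri, and H.~Kunduri, \emph{Proof of the mass-angular momentum inequality for bi-axisymmetric black holes with spherical topology}, Adv. Theor. Math. Phys. \textbf{20} (2016).

\bibitem{AK} A.~Alaee and H.~Kunduri, \emph{A Penrose-type inequality with angular momenta for black holes with 3-sphere horizon topology}, J. Geom. Anal. \textbf{33} (2023).

\bibitem{Ba86} R.~Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986).

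\bibitem{Ba89} R.~Bartnik, \emph{New definition of quasilocal mass}, Phys. Rev. Lett. \textbf{62} (1989).

\bibitem{Be} A.~Beurling, \emph{An extension of the Riemann mapping theorem}, Acta Math. \textbf{90} (1953).

\bibitem{Br} H.~L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001).

\bibitem{BL} H.~L. Bray and D.~A. Lee, \emph{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. \textbf{148} (2009).

\bibitem{Ch} P.~T. Chru\'sciel, \emph{Mass and angular-momentum inequalities for axi-symmetric initial data sets. I. Positivity of mass}, Ann. Physics \textbf{323} (2008).

\bibitem{CN} P.~T. Chru\'sciel and L.~Nguyen, \emph{A lower bound for the mass of axisymmetric connected black hole data sets}, Classical Quantum Gravity \textbf{28} (2011).

\bibitem{Da} S.~Dain, \emph{Proof of the angular momentum-mass inequality for axisymmetric black holes}, J. Differential Geom. \textbf{79} (2008).

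\bibitem{DG} S.~Dain and M.~E. Gabach-Cl\'ement, \emph{Geometrical inequalities bounding angular momentum and charges in General Relativity}, Living Rev. Relativ. \textbf{21} (2018).

\bibitem{ER} R.~Emparan and H.~S. Reall, \emph{Black holes in higher dimensions}, Living Rev. Relativ. \textbf{11} (2008).

\bibitem{GJR} M.~E. Gabach-Cl\'ement, J.~L. Jaramillo, and M.~Reiris, \emph{Proof of the area-angular momentum-charge inequality for axisymmetric black holes}, Classical Quantum Gravity \textbf{30} (2013).

\bibitem{Ga} J.~B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{Ho} S.~Hollands, \emph{Horizon area-angular momentum inequality in higher-dimensional spacetimes}, Classical Quantum Gravity \textbf{29} (2012).

\bibitem{HY} S.~Hollands and S.~Yazadjiev, \emph{Uniqueness theorem for 5-dimensional black holes with two axial Killing fields}, Comm. Math. Phys. \textbf{283} (2008).

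\bibitem{HI} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001).

\bibitem{Ja} P.~S. Jang, \emph{Note on cosmic censorship}, Phys. Rev. D \textbf{20} (1979).

\bibitem{KK} M.~Khuri and H.~Kunduri, \emph{The spacetime Penrose inequality for cohomogeneity one initial data}, Adv. Theor. Math. Phys. \textbf{29} (2025).

\bibitem{KSW} M.~Khuri, B.~Sokolowsky, and G.~Weinstein, \emph{A Penrose-type inequality with angular momentum and charge for axisymmetric initial data}, Gen. Relativity Gravitation \textbf{51} (2019).

\bibitem{Mai} D.~Maison, \emph{Ehlers--Harrison-type transformations for Jordan's extended theory of gravitation}, Gen. Relativity Gravitation \textbf{10} (1979).

\bibitem{MS} C.~Mantoulidis and R.~Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity \textbf{32} (2015).

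\bibitem{Maz} P.~O. Mazur, \emph{Proof of uniqueness of the Kerr--Newman black hole solution}, J. Phys. A \textbf{15} (1982).

\bibitem{MW} S.~McCormick and M.~Wolff, \emph{Extensions of spacetime Bartnik data and estimates for the Bartnik mass outside of time-symmetry}, arXiv:2602.13096.

\bibitem{MP} R.~C. Myers and M.~J. Perry, \emph{Black holes in higher dimensional space-times}, Ann. Physics \textbf{172} (1986).

\bibitem{OA1} OpenAI, \emph{The Kerr--Newman Penrose inequality for axisymmetric electrovacuum exteriors}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Spacetime Penrose inequalities: enclosing area, charge, and rigidity}, preprint (2026), github.com/openai/math.

\bibitem{Po} Ch.~Pommerenke, \emph{Univalent functions}, Vandenhoeck \& Ruprecht, 1975.

\bibitem{SZ} R.~Schoen and X.~Zhou, \emph{Convexity of reduced energy and mass angular momentum inequalities}, Ann. Henri Poincar\'e \textbf{14} (2013).

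\end{thebibliography}

\end{document}
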